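\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\fM}{\mathfrak M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cA}{\mathcal A}

\title{\bf Edge Universality for Non-Hermitian Inhomogeneous Random Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

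\begin{abstract}
We study real and complex matrices with independent centered entries and no symmetry constraint. After a diagonal similarity and a rescaling, the variance profile is a Markov matrix. Let $t_N$ be its mixing time, and let $\tau$ bound both the expected number of visits to a site before that time and the squared size of an entry. We prove that if $t_N\tau\le N^{-\fc}$, then the eigenvalues at the spectral edge converge to the Ginibre edge process, after a deterministic correction of the edge location. For real matrices at the two real edge points we assume in addition that $\tau\le N^{-1/2-\fc}$. The exponent in the condition on $t_N\tau$ is sharp. The profile need not be doubly stochastic, and the entries need not be symmetric or have a density. The theorem covers
\begin{enumerate}
\item band matrices on a $d$-dimensional torus of side $L$, with bandwidth $W\ge L^{3/4+\epsilon}$ for $d=1$ and $W\ge L^{2/(d+2)+\epsilon}$ for $d\ge2$;
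\item dense or sparse matrices with any profile of order $1/N$ and average degree at least $N^\epsilon$;
\item random signings of any fixed regular expanding digraph of degree at least $N^\epsilon$.
\end{enumerate}
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Non-Hermitian inhomogeneous random matrices}

The eigenvalues of an $N\times N$ matrix with i.i.d.\ centered entries of variance $1/N$ fill the unit disc. Near a boundary point, on the scale $N^{-1/2}$, they are asymptotically distributed like those of a Gaussian (Ginibre) matrix, provided the entries have enough moments \cite{CES21}. This is the non-Hermitian counterpart of the Tracy--Widom law. A matrix that describes a network or a disordered medium usually has a geometry, however. Its variances $P_{ab}=\E|X_{ab}|^2$ may be supported on a band or on the edges of a sparse graph, and they may differ from site to site.

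For Hermitian matrices, Liu and Zou \cite{LZ25} showed that edge universality follows from mixing properties of the random walk with transition matrix $P$. One of the problems they leave open is to find conditions for eigenvalue universality in the non-Hermitian case. They also ask about profiles that violate their short-time mixing hypothesis, where the edge may move, about skewed or sparser entries, and about profiles that are not doubly stochastic. We take up the non-Hermitian problem at the edge, in a setting that allows all of these features.

\begin{quote}
\textbf{Question.} \emph{Which variance profiles give a non-Hermitian random matrix the edge statistics of the Ginibre ensemble?}
\end{quote}

\subsection{Model and main results}

\begin{definition}[Non-Hermitian inhomogeneous matrices]\label{def:model}
Let $X$ be an $N\times N$ random matrix, let $P_{ab}=\E|X_{ab}|^2$, and let $\tau=\tau_N>0$. We make the following assumptions, with constants $C_k$ independent of $N$.
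\begin{enumerate}[leftmargin=*,label=(A\arabic*)]
\item\label{A1} \textbf{(Entries)} The entries are independent and centered. Either they are all real (the real case), or $\E X_{ab}^2=0$ for all $a,b$ (the complex case).
\item\label{A2} \textbf{(Variance profile)} The rows of $P$ sum to $1$, and $P$ has a stationary distribution $\pi$ with $C_0^{-1}\le N\pi_a\le C_0$.
\item\label{A3} \textbf{(Moments)} For all $k\ge3$, $\ \E|X_{ab}|^k\le C_kP_{ab}\,\tau^{(k-2)/2}$.
\end{enumerate}
The \emph{effective dimension} of $X$ is $n=\lfloor 1/\sum_a\pi_a^2\rfloor$.
\end{definition}

The condition on the row sums is only a normalization. If an irreducible profile has Perron eigenvalue $\lambda$ and left and right Perron vectors $l,r$, replace $X_{ab}$ by $X_{ab}(r_b/\lambda r_a)^{1/2}$. This divides the eigenvalues by $\sqrt\lambda$ and makes the profile stochastic, with $\pi_a\propto l_ar_a$.

\begin{definition}[Mixing]\label{def:mix}
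The chain $P$ is \emph{$(t_N,\tau)$-mixing} if, for all $a,b$,
\begin{enumerate}[leftmargin=*,label=(B\arabic*)]
\item\label{B1} \textbf{(Few early visits)} $\ \sum_{k=1}^{t_N}(P^k)_{ab}\le\tau$;
\item\label{B2} \textbf{(Equilibrium at time $t_N$)} $\ |(P^{t_N})_{ab}-\pi_b|\le\pi_b/2$.
\end{enumerate}
\end{definition}

Summing \ref{B1} over $b$ gives $\tau\ge t_N/N$. The Short-to-Long Mixing condition of \cite{LZ25}, on which this definition is modelled, corresponds to the extreme case $\tau=O(t_N/N)$.

Fix $z_0$ with $|z_0|=1$. If $\lambda_j$ are the eigenvalues of a real or complex $n\times n$ Ginibre matrix with entries of variance $1/n$, then $\sum_j\delta_{\sqrt n(\lambda_j-z_0)}$ converges in distribution to a point process $\mathrm{Gin}_{z_0}$ \cite{FH99,BS09,FM09}. It is Pfaffian for real matrices at $z_0=\pm1$. In all other cases it is determinantal, with intensity $(2\pi)^{-1}\operatorname{erfc}(\sqrt2\operatorname{Re}\bar z_0\zeta)$. Off the real axis its intensity is always absolutely continuous.

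\begin{theorem}[\bf Edge universality]\label{thm:main}
Let $X$ be as in Definition \ref{def:model}, and let $P$ be $(t_N,\tau)$-mixing with
\begin{equation}\label{eq:cond}
t_N\,\tau\le N^{-\fc}
\end{equation}
for a fixed $\fc>0$. Fix $z_0$ with $|z_0|=1$. If $X$ is real and $z_0=\pm1$, assume also that $\tau\le N^{-1/2-\fc}$. Then there are deterministic numbers $r_N=1+O(\tau\log N)$ such that
\[
\sum_{j=1}^N\delta_{\sqrt n\,(\lambda_j(X)/r_N-z_0)}\ \longrightarrow\ \mathrm{Gin}_{z_0}
\]
in distribution for the vague topology. If $\tau\le N^{-1/2-\fc}$, one may take $r_N=1$.
\end{theorem}

The examples in the abstract are Theorems \ref{thm:band}, \ref{thm:sparse} and \ref{thm:sign}.

\begin{remark}[Sharpness]
Condition \eqref{eq:cond} forces $t_N\le N^{(1-\fc)/2}$, and it says no more than this when $\tau\asymp t_N/N$. This is the Thouless criterion for the non-Hermitian edge: the walk must mix before the inverse eigenvalue spacing $N^{1/2}$. Proposition \ref{prop:sharp} gives, for every small $\epsilon>0$, a profile with $t_N\tau\asymp N^{2\epsilon}$ whose edge process is different.
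\end{remark}

\begin{remark}[The correction]
The number $r_N$ depends on $z_0$ and on the law of $X$. It comes from the differential equation \eqref{eq:ode}, whose coefficients are finite sums of diagrams. Since $\tau$ may be as large as $N^{-\fc}$, these diagrams must be followed to an order proportional to $1/\fc$ to locate the edge within $o(N^{-1/2})$.
\end{remark}

\subsection{Previous results}

\paragraph{Universality for non-Hermitian matrices.}
Tao and Vu \cite{TV15} proved local universality when four moments match the Gaussian ones. The matching condition was removed at the edge by Cipolloni, Erd\H os and Schr\"oder \cite{CES21}, and in the complex bulk by Maltsev and Osman \cite{MO24}. Edge universality was extended to Erd\H os--R\'enyi digraphs of degree $N^\epsilon$ by He \cite{He23}, and to additive deformations in \cite{CCEJ25}. The Gumbel law for the spectral radius is proved in \cite{CEX23}. In all of these works the variances are equal.

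\paragraph{Variance profiles and band matrices.}
The global spectrum for general profiles is studied in \cite{CHNR18,HL25}. For profiles of order $1/N$, Alt, Erd\H os and Kr\"uger \cite{AEK21} proved a local law up to the edge and located the spectral radius within $N^{-1/2+\epsilon}$. This does not identify the edge statistics. For one-dimensional Gaussian band matrices, M.~and T.~Shcherbina \cite{SS25} analysed characteristic polynomials. Han \cite{Han26} recently proved the transition between Poisson and Ginibre bulk statistics at $W\asymp N^{1/2}$ for a complex Gaussian block model, and he lists the edge and non-Gaussian entries as open problems. The Hermitian results closest to ours are \cite{Sod10,LZ25,LZ26}, which use the moment method.

\paragraph{Methods.}
We use the cumulant expansion \cite{KKP96,HK17}, and the self-consistent equation for $|G_{xy}|^2$ from \cite{EKYY13}. Iterating that equation to high order, and collecting a self-energy, goes back to \cite{YYY21} for Hermitian band matrices. Moving the edge along an interpolation is an idea of Lee and Schnelli \cite{LS18}. A smooth cutoff on the least singular value is used in a comparison argument in \cite{CEX23}.

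\subsection{Key contributions}

\begin{enumerate}[leftmargin=*]
\item \textbf{Comparison without Hermitization.} The number of eigenvalues inside a contour is locally constant as long as the resolvent is bounded on the contour. Multiplied by a cutoff in the resolvent norm, it becomes a smooth function of the matrix, and we interpolate this function directly. Girko's formula is not used. The only least singular value estimate we need is for the Ginibre ensemble.
\item \textbf{A single term survives.} Every term in the derivative along the interpolation is negligible, or else a deterministic multiple of one quantity $Q$. A dilation of the matrix produces the same quantity, so a suitable dilation cancels them all.
\item \textbf{Non-uniform stationary measures.} A second interpolation, along which $\sum_a\pi_a^2$ is constant, shows that $\pi$ enters only through the effective dimension.
\end{enumerate}

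\subsection{Structure of this paper}

Section \ref{sec:rules} introduces the cutoffs and the expansion rules. Section \ref{sec:apriori} bounds the resolvent entries. Section \ref{sec:diag} analyses the diagram functions, and Section \ref{sec:proof} proves Theorem \ref{thm:main}. Section \ref{sec:appl} contains applications and questions. The estimate for Ginibre matrices is proved in Appendix \ref{app}.

\medskip\noindent\textbf{Notation.} We may assume $\fc\le1/8$. Put
\begin{equation}\label{eq:par}
\ep=N^{-1/4},\qquad \eta=N^{-\fc/8},\qquad m=\max(\ep,\tau^{1/2}/\eta),\qquad \Lambda=N^{\delta}.
\end{equation}
We write $A\lesssim B$ if $|A|\le C'\Lambda^CB$, where $C$ depends only on $\fc$ and $C'$ does not depend on $N$. We take $\delta>0$ so small that $\Lambda^C\le\eta^{-1/10}$ for each of the finitely many such $C$ that occur. An event holds \emph{with overwhelming probability} if it fails with probability $O(N^{-D})$ for every $D$. The all-ones column vector is $\one$.

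\section{Cutoffs and expansion rules}\label{sec:rules}

\subsection{Setting}

Call a matrix \emph{$t$-spread} if its entries are $O(\tau)$ and its absolute row and column sums are $O(t)$. In Sections \ref{sec:rules}--\ref{sec:diag}, $Z$ is an $N\times N$ matrix that satisfies \ref{A1} and \ref{A3} with a variance profile $S$, not necessarily stochastic. Further, $\Pi=\one\pi^T$ for a probability vector $\pi$ with entries $O(1/N)$, and $t\ge1$. We assume:
\begin{enumerate}[leftmargin=*,label=(S\arabic*)]
\item\label{S1} $S$ is $1$-spread, and $S\Pi=\Pi S=\lambda\Pi$ with $\lambda=1+o(1)$.
\item\label{S2} For $|\omega|\ge1-1/(10t)$, the series $\sum_{k\ge1}\omega^{-k-1}S^k(I-\Pi)$ converges and is $t$-spread.
\item\label{S3} $\tau\ge1/N$ and $tm^2=O(\eta^4)$.
\end{enumerate}
We say that we are in the \emph{dense case} if $\tau=O(N^{-1/2-\fc})$. This is assumed whenever $Z$ is real and $z_0=\pm1$.

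\subsection{A smooth counting function}

Let $n\asymp N$. Fix finitely many bounded axis-parallel rectangles $B_l$ with no side on the real axis. Let $\mathbf n(Z)$ be the vector of the numbers of eigenvalues in the sets $z_0+n^{-1/2}B_l$. Let $\Gamma$ be the union of the boundaries of these sets, and let $\cZ\subset\Gamma$ be a $1/N$-net with $|\cZ|\le N$. For $z\in\cZ$ write
\[
G=G(z)=(z-Z)^{-1},\qquad G^\circ=G-z^{-1}I,\qquad h_z=\frac1{\ep^2N^2}\sum_{x,y}|G_{xy}|^2 .
\]
The \emph{control variables} $g_i$ are the following quantities, for $z\in\cZ$ and $x,y\le N$:
\begin{equation}\label{eq:control}
\frac{|G^\circ_{xy}|^2}{m^2},\qquad \frac1{\ep^2N}\sum_e|G^\circ_{xe}|^2,\qquad \frac1{\ep^2N}\sum_e|G^\circ_{ey}|^2 .
\end{equation}
There are at most $3N^3$ of them. With $p=\lceil10/\delta\rceil$, set
\[
h=\sum_{z\in\cZ}(h_z/\Lambda)^p,\qquad H=\sum_i(g_i/\Lambda^2)^p,
\]
and put $h=H=\infty$ if $\cZ$ meets the spectrum. Fix a smooth non-increasing function $\chi$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty]$. For a set $\cA$ of integer vectors define
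\begin{equation}\label{eq:Phi}
\Phi(Z)=\mathbf 1\{\mathbf n(Z)\in\cA\}\,\chi(h)\,\chi(H).
\end{equation}

If $h\le3$, then $\|G\|\le(3\Lambda)^{1/2}N^{3/4}$ on $\cZ$. So $\Gamma$ contains no eigenvalue and $\mathbf n$ is locally constant. Hence $\Phi$ is a smooth function on $\mathbb C^{N\times N}$ with bounded derivatives. On $\{H\le4\}$ we have, for all $x,y$,
\begin{equation}\label{eq:env}
G^\circ_{xy}\lesssim m,\qquad \frac1N\sum_e\big(|G_{xe}|^2+|G_{ey}|^2\big)\lesssim\ep^2 ,
\end{equation}
and the second bound also holds for $G^\circ$ and for $I$ in place of $G$.

On the same set, H\"older's inequality gives $\Lambda^{-2k}\sum_i(g_i/\Lambda^2)^{p-k}\le4$ for $k\le p$. Thus, for each fixed $k$, the array of $k$-th partial derivatives of $\chi(H/2)$ in the variables $g_i$ has bounded $\ell^1$ norm. The same holds for $\chi(H)$, and for $\chi(h)$ in the variables $h_z$.

\subsection{Integration by parts}

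The letters $R,R'$ stand for matrices $G(z)$ or entrywise conjugates $\overline{G(z)}$, with $z\in\cZ$. These are the two \emph{types}. Accordingly let $(\zeta,Z^R)$ be $(z,Z)$ or $(\bar z,\bar Z)$, so that
\[
R^\circ:=R-\zeta^{-1}I=\zeta^{-1}Z^RR=\zeta^{-1}RZ^R .
\]
Let $\partial_{cd},\bar\partial_{cd}$ be the Wirtinger derivatives in $Z_{cd}$. Each annihilates one type and acts on the other by
\begin{equation}\label{eq:der}
R_{uv}\longmapsto R_{uc}R_{dv}.
\end{equation}
A pair $(R,R')$ is \emph{correlated} if the types are opposite or $Z$ is real. Then $\E Z^R_{cd}Z^{R'}_{cd}=S_{cd}$, and otherwise this expectation vanishes. We write $\omega=\zeta\zeta'$. A correlated pair is \emph{resonant} if the types are opposite or $z_0=\pm1$. For the other correlated pairs, $\omega$ stays away from $1$.

The cumulant expansion \cite{KKP96,HK17} states that, for a centered complex variable $\xi$ and smooth $F$,
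\[
\E[\xi F]=\sum_{1\le a+b\le K}\frac{\kappa_{a+1,b}}{a!\,b!}\,\E[\partial^a\bar\partial^bF]+O\big(\E|\xi|^{K+2}\sup|D^{K+1}F|\big),
\]
where $\kappa_{a,b}$ is the joint cumulant of $a$ copies of $\xi$ and $b$ copies of $\bar\xi$. We apply it only to products of resolvent entries and cutoffs supported in $\{H\le4\}$. By \eqref{eq:env} and \eqref{eq:der}, each derivative costs at most $\Lambda^C/m$ with an absolute constant $C$. Each further moment gives a factor $\tau^{1/2}\le\eta m$. So the remainders are smaller than any prescribed power of $N$ for large $K$, and we omit them.

We obtain the \emph{single rule}
\begin{equation}\label{eq:single}
\zeta\,\E[R^\circ_{bv}F]=\sum_d\sum_{J\ge1}\E\big[\cD^J_{bd}(R_{dv}F)\big].
\end{equation}
Here $\cD^J_{bd}$ denotes a combination of derivatives of order $J$ in $Z_{bd}$, with coefficients $O(S_{bd}\tau^{(J-1)/2})$. The operator $\cD^1_{bd}$ acts only on matrices correlated with $R$.

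For a correlated pair and fixed $v,v'$, put $T_c=R_{cv}R'_{cv'}$ and $T^\circ_c=R^\circ_{cv}R'^\circ_{cv'}$. Then $\omega T^\circ_c=\sum_{d,d'}Z^R_{cd}Z^{R'}_{cd'}R_{dv}R'_{d'v'}$. Expanding in both factors of $Z$ gives
\begin{gather}
\omega\,\E[T^\circ_cF]=\E[(ST)_cF]+\cH_c(F),\label{eq:double}\\
\cH_c(F)=\sum_{d,d'}\sum_{J,J'\ge1}\E\big[\cD^J_{cd}\cD^{J'}_{cd'}(R_{dv}R'_{d'v'}F)\big]+\sum_d\sum_{J\ge1}\E\big[\widetilde\cD^J_{cd}(T_dF)\big].\label{eq:H}
\end{gather}
The operator $\widetilde\cD^J_{cd}$ has order $J$ and coefficients $O(S_{cd}\tau^{J/2})$. It arises, as does the term $ST$, when a derivative from the first expansion falls on the second factor of $Z$.

Let $U=\sum_{k\ge0}\omega^{-k-1}S^k(I-\Pi)$ for a resonant pair. For a non-resonant pair, add $\Pi/(\omega-\lambda)$ to this sum. Then $U(\omega-S)$ equals $I-\Pi$ in the first case and $I$ in the second. In both cases $U$ commutes with $S$, and the matrices $U-\omega^{-1}I$ and $US$ are $t$-spread. From \eqref{eq:double} we get the \emph{pair rule}
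\begin{equation}\label{eq:pair}
\E[T^\circ_bF]=\E[(\Pi T^\circ)_bF]+\sum_d(US)_{bd}\,\E[(T_d-T^\circ_d)F]+\sum_cU_{bc}\,\cH_c(F).
\end{equation}
The first term on the right is the \emph{stationary term}. It is absent for a non-resonant pair.

Both rules have transposed versions for column indices. The stationary term averages a row index with weights $\pi_e$. It averages a column index $b$ with weights $1/N$ and multiplies the result by $N\pi_b=O(1)$.

\subsection{Power counting}

We apply the rules to products of entries $R^\circ_{uv}$. An index is \emph{internal} if it is held fixed for the moment, and \emph{external} if it will be averaged with weights $O(1/N)$. Distinct internal indices have distinct values. A derivative acts on an entry by \eqref{eq:der}. We also allow it to create two entries $R_{uc}R_{dv}$ with $u,v$ external, which is its effect on $\chi(h)$.

The summation indices $c,d,d'$ become internal. We split their sums according to whether they are \emph{old}, that is, equal to an existing internal index, or \emph{new}, and according to their coincidences with each other. Then we write every full entry as $R^\circ_{uv}+\zeta^{-1}\delta_{uv}$.

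For each resulting term, the absolute values of its deterministic coefficient, summed over $c,d,d'$, will be bounded by $C\tau^{\nu/2}$ or by $Ct\tau^{\nu/2}$. In the second case we call the term \emph{slow}. Its \emph{gain} is
\[
\nu+(\text{number of derivatives})-(\text{number of deltas with two internal indices}).
\]

\begin{lemma}\label{lem:gain}
\begin{enumerate}[leftmargin=*,label=(\roman*)]
\item In the single rule at an internal index $b$, no term is slow and every gain is nonnegative. A term of gain zero has one of two forms. Either two correlated entries have their row index changed from $b$ to a new index and nothing else changes, or some entries disappear and none is created.
\item Let $u$ be a vector with $\|u\|_1=O(t)$ and $\|u\|_\infty=O(\tau)$. Alternatively, let $u$ be the coordinate vector at an internal index $b$ that is the row index of no entry outside the pair. Then every term of $\sum_cu_c\cH_c$ has gain at least $1$, and every slow term has gain at least $2$. A term with $J$ derivatives in total has $\nu\ge J-2$.
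\end{enumerate}
\end{lemma}

\begin{proof}
(i) After $J$ derivatives, the full entries are $J+1$ entries with row index $d$ and at most $J$ other entries $R_{ub}$. The latter give an internal delta only if $u=b$. The former give one only if $d$ is old.

If $d$ is new, then $\nu=J-1$ and the gain is at least $(J-1)+J-J$. It vanishes only if $J=1$ and the derivative falls on an entry with row index $b$, producing $\delta_{bb}$. This is the first form. If $d$ is old, then $S_{bd}=O(\tau)$ and $\nu=J+1$. The gain is then at least $(J+1)+J-(2J+1)=0$, with equality only if all full entries become deltas. This is the second form.

(ii) Call $d$ \emph{pinned} if it is old or equal to $c$, and likewise for $d'$. Each pinned index gives a factor $\tau$, and so does a coincidence $d=d'$ of unpinned indices in the first sum of \eqref{eq:H}. For the first kind of $u$, an old $c$ gives a factor $\tau$. If $c$ is new and $d$ equals an old index $v$, we use $\sum_c|u_c|S_{cv}=O(\tau)$, and likewise for $d'$. So a term is slow only if $c$ is new and neither $d$ nor $d'$ is old.

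At first, count only the deltas in rows $d$ and $d'$. In the first sum of \eqref{eq:H}, the index $d$ contributes $2J-1\ge J$ to the gain if it is not pinned. If it is pinned, it contributes at least $(J+1)+J-(J+1)=J$. Together with $d'$ this gives at least $J+J'\ge2$.

In the second sum there are $J+2$ entries in row $d$. The contribution is $2J$ if $d$ is not pinned, and at least $(J+2)+J-(J+2)=J$ if $d$ is old. If $d=c$ is new, then only entries $R_{dc}$ can give deltas. There are at most $J$ of these, so the contribution is at least $J+2$.

In every case the count is at least the number of derivatives, and it is at least $2$ for slow terms. The remaining internal deltas come from entries $R_{uc}$ in which $u=c$ is an old row index. There is at most one for each derivative. They cannot occur for the second kind of $u$. For the first kind they require $c$ to be old, which adds $2$ to $\nu$, so the gain is still at least $2$. The last assertion follows from the sizes of the coefficients in \eqref{eq:H}.
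\end{proof}

\section{A priori bounds for the resolvent}\label{sec:apriori}

We show that the cutoff $\chi(H)$ is almost never in its transition region. Fix $z\in\cZ$. Let $V$ be either the column $e_y/m$ or the matrix $I/(\ep\sqrt N)$, and put $\gamma_b=\|e_b^*G^\circ V\|^2$. These are the control variables of the first two kinds in \eqref{eq:control}.

\begin{lemma}\label{lem:que}
With overwhelming probability, $H\le2$ implies $(S\gamma)_x\le1+CN^{-1}\sum_b\gamma_b$.
\end{lemma}

\begin{proof}
Put $\Psi=(S\gamma-S\Pi\gamma)_x$ and $Y=\chi(H/2)\Psi$. It suffices to show that $|Y|\le1$ with overwhelming probability. Fix an integer $q\ge1$ and let $F=\chi(H/2)Y^{2q-1}$.

Up to normalization, $\gamma_b$ is $T_b^\circ$ for the pair $(G,\bar G)$, with a column index that is fixed or averaged. Multiply \eqref{eq:pair} by $S_{xb}$ and sum over $b$. This expresses $\E Y^{2q}=\E[\Psi F]$ through the last two terms of \eqref{eq:pair}, with the row of $U$ replaced by $u=(SU)_{x\,\cdot}$. Here $\|u\|_1=O(t)$ and $\|u\|_\infty=O(\tau)$. The term with $T-T^\circ$ is
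\[
\lesssim(\tau/m^2+t\ep^2)\,\E|F|\lesssim\eta\,\E|Y|^{2q-1}.
\]

Consider a term of $\sum_cu_c\cH_c(F)$ with $J$ derivatives. The quantity $\Psi$ is a linear function of the control variables, and its coefficients have bounded $\ell^1$ norm. So the partial derivatives of $F$ of order $l\le J$ in the control variables have $\ell^1$ norm $O(\Lambda^{CJ}|Y|^{(2q-1-J)_+})$. By the chain rule, each such partial derivative multiplies derivatives of the pair and of $l$ control variables.

Fix these variables and regard their fixed indices as internal. Lemma \ref{lem:gain}(ii) then applies to the product. The number of entries with an external index does not change, and we bound these entries by \eqref{eq:env} and the Cauchy--Schwarz inequality. We bound the other entries by $C\Lambda m$. Since $\tau^{1/2}\le\eta m$, the sum over $c,d,d'$ is $O(\Lambda^{C(J+1)}\eta^\nu m^{\rm gain})$, with an extra factor $t$ for a slow term. By the lemma and \ref{S3}, this is $O(\Lambda^{C(J+1)}\eta^{\max(1,J-1)})$.

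With $\kappa=\Lambda^C\eta^{1/3}$, where $C$ is absolute, we conclude that
\[
\E Y^{2q}\le C_q\sum_{J\ge0}\kappa^{J+1}\,\E|Y|^{(2q-1-J)_+}+N^{-q},
\]
and the sum is finite. Young's inequality gives $\E Y^{2q}\le C_q'\kappa^{2q}$. Markov's inequality finishes the proof.
\end{proof}

\begin{proposition}\label{prop:apriori}
For every $D$, $\ \PP(h\le2,\ 1\le H\le2)=O(N^{-D})$.
\end{proposition}

\begin{proof}
Let $G^{(x)}$ be the resolvent of $Z$ with row $x$ set to zero. It exists when $G_{xx}\ne0$, and hence on $\{H\le2\}$. The resolvent identity gives
\[
e_x^*G^\circ=G_{xx}\sum_dZ_{xd}\,e_d^*G^{(x)},\qquad G^{(x)}=G-\frac{Ge_x\,e_x^*G^\circ}{G_{xx}} .
\]
The vectors $v_d=e_d^*G^{(x)}V$ are independent of row $x$. By Rosenthal's inequality in Hilbert space and \ref{A3}, with overwhelming probability
\[
\Big\|\sum_dZ_{xd}v_d\Big\|^2\le\Lambda^{1/4}\Big(\sum_dS_{xd}\|v_d\|^2+\tau\max_d\|v_d\|^2\Big).
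\]
On $\{H\le2\}$, the second identity and $e_x^*G^{(x)}=e_x^*/z$ show that $\|v_d\|\le\gamma_d^{1/2}+1+2\|e_d^*V\|$. Here $\|e_d^*V\|$ is $\delta_{dy}/m$ or $\ep$. Together with Lemma \ref{lem:que}, this gives
\begin{equation}\label{eq:improve}
\gamma_x\le C\Lambda^{1/4}\Big(1+\frac1N\sum_b\gamma_b\Big).
\end{equation}

Suppose also that $h\le2$. For $V=I/(\ep\sqrt N)$, the average in \eqref{eq:improve} is at most $2h_z+1\le C\Lambda$. So the control variables of the second kind are $O(\Lambda^{5/4})$. By the transposed argument, so are those of the third kind. For $V=e_y/m$, the average is at most a variable of the third kind, because $m\ge\ep$. Hence every $g_i$ is $O(\Lambda^{3/2})$, and $H\le3N^3(C\Lambda^{-1/2})^p<1$.
\end{proof}

All our integrands are polynomially bounded. From now on we may therefore discard every term in which a derivative falls on $\chi(H)$.

\section{Analysis of diagram functions}\label{sec:diag}

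\subsection{Definition and upper bounds}

Regard $\chi(h)$ as a function of the entries $R_{xy}$, indexed by $i=(R,x,y)$, and treat the two types as independent variables. Let $f_{i_1\dots i_k}$ be its $k$-th partial derivative multiplied by $\mathbf 1\{\mathbf n\in\cA\}\chi(H)$.

\begin{definition}\label{def:diag}
A \emph{diagram function} is an expression
\[
\fM=\sum_{i_1,\dots,i_k}\ \sum_{\mathbf c}w(\mathbf c)\ \operatorname*{avg}_{\mathbf e}\ \E[f_{i_1\dots i_k}\,\cP],\qquad k\ge1,
\]
with the following structure.
\begin{itemize}[leftmargin=*]
\item The index $i_l=(R_l,x_l,y_l)$ runs over all triples in which $R_l$ has a prescribed type. The factor $\cP$ is a product of entries of $R^\circ_1,\dots,R^\circ_k$.
\item The internal indices $\mathbf c$ take distinct values. The external indices are the $x_l$, the $y_l$ and the \emph{free} indices $\mathbf e$.
\item Each $x_l$ occurs once in $\cP$, as a row index of $R_l^\circ$. Each $y_l$ occurs once, as a column index of $R^\circ_l$. No entry contains both an $x_l$ and a $y_{l'}$.
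\item Each free index occurs in exactly two entries, which form a resonant pair. It is either their row index, averaged with weights $\pi_e$, or their column index, averaged with weights $1/N$.
\item The weight $w$ is deterministic and analytic in $\zeta_1,\dots,\zeta_k$ in discs of radius $c_1/t$ about $z_0$ or $\bar z_0$, where $c_1>0$ is a small constant. There it satisfies $\|w\|_1\le CNt^j\tau^{\nu/2}$ for specified integers $j,\nu\ge0$.
\end{itemize}
An entry is \emph{short} if both of its indices are internal, and \emph{long} otherwise. Let $s$ be the number of short entries and $k+\ell$ the number of long ones, so that $\ell\ge k$. The \emph{order} is $o=\nu+s+\ell$. We call $\fM$ \emph{good} if
\[
o\ge2j+2,\qquad\text{and}\qquad \nu\ge2\ \text{ or }\ o+\nu\ge5 .
\]
\end{definition}

\begin{lemma}\label{lem:bound}
We have $\fM\lesssim Nt^j\tau^{\nu/2}m^s\ep^\ell$. If one or more long entries are replaced by Kronecker deltas, the bound improves by a factor $\ep^2$, and by $\ep^3$ if $\ell=1$. In particular, such a term is $\lesssim\eta$ whenever $o\ge\max(3,2j+2)$.
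\end{lemma}

\begin{proof}
Each $h_z$ is bilinear in $G$ and $\bar G$. So $f_{i_1\dots i_k}$ is a sum over partial pairings of $i_1,\dots,i_k$. An unpaired $i=(R,x,y)$ gives a factor $\ep^{-2}N^{-2}\overline{R_{xy}}$. A pair gives $\ep^{-2}N^{-2}$ and forces its two triples to have the same $x,y$ and conjugate matrices. The remaining factor is a derivative of $\chi(h)$ in the $h_z$, which is summable over the spectral parameters.

Every external index is now averaged with weights $O(1/N)$ and occurs in exactly two factors. By repeated use of the Cauchy--Schwarz inequality, the average is bounded by the product of the $L^2$ norms of the factors that contain an external index. Each of these norms is $\lesssim\ep$ by \eqref{eq:env}. Thus $f$ contributes $\ep^{-k}$, the long entries contribute $\ep^{k+\ell}$, and the short entries contribute $m^s$.

Suppose that a long entry is replaced by $\delta_{uv}$, with $v$ external. Call the other factor that contains $v$ its \emph{partner}. The sum over $v$ gives $O(1/N)=O(\ep^4)$, and the partner is $O(1)$. These two bounds replace two factors $\ep$, so we gain $\ep^2$. Any further deltas are treated like entries. We record two refinements:
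\begin{equation}\label{eq:refine}
\parbox{0.85\textwidth}{the improvement is $\ep^2m$ if the partner is an entry $R^\circ$, and it is $\ep^3$ if $u$ is internal and the partner comes from $f$.}
\end{equation}
Indeed, in the second case the partner keeps an external index, and its $L^2$ norm is $\lesssim\ep$. If $\ell=1$, then $k=1$ and there is no free index, so we are in that case.

Since $N\ep^4=1$ and $\ep,\tau^{1/2}\le m$, the improved bound is at most $t^jm^{o-2}$. The last claim follows from \ref{S3}.
\end{proof}

\subsection{Asymptotics for good diagram functions}

The one quantity that survives the expansion is the real number
\begin{equation}\label{eq:Q}
Q=\sum_{a,b}\Pi_{ab}\,\E[\partial_{ab}\bar\partial_{ab}\Phi].
\end{equation}
We call an expression \emph{reducible} if it differs from $\alpha Q$ by an error $\lesssim t\eta$, where $|\alpha|\le Ct\tau$ and $\alpha$ does not depend on the rectangles, on $\cA$ or on $\delta$. In the dense case we require $\alpha=0$. An error $\lesssim t\eta$ is called \emph{negligible}.

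\begin{proposition}\label{prop:good}
Every good diagram function whose weight does not depend on the rectangles, on $\cA$ or on $\delta$ is reducible.
\end{proposition}

\begin{proof}
\textbf{Step 1: The expansion.} Stop if $\ell\ge4$, if $o\ge8/\fc$, or if no entry has an internal index. Otherwise, up to transposition, choose an internal index $b$ that is the row index of some entry. If it is the row index of exactly two entries and they are correlated, apply the pair rule \eqref{eq:pair}. In every other case apply the single rule \eqref{eq:single} to one of these entries. In the last term of \eqref{eq:pair}, write $U=\omega^{-1}I+(U-\omega^{-1}I)$ and use Lemma \ref{lem:gain}(ii) on each part.

A term that has no delta with an external index is again a diagram function. Each derivative raises $s+\ell$ by one, so the order increases by the gain. The exponent $j$ increases, by one, only for a slow term. The stationary term has the same $j,\nu,o$ as before. In the middle term of \eqref{eq:pair}, an internal delta gives a factor $(US)_{bv}=O(\tau)$ and removes one or two short entries, so the order rises by $1$ or $0$. By Lemma \ref{lem:gain}, all these diagram functions are good.

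A good diagram function has $o\ge3$. So the terms that have a delta with an external index are negligible by Lemma \ref{lem:bound}. This includes those from the middle term of \eqref{eq:pair}, where the sum over $d$ costs at most one more factor $t$.

\textbf{Step 2: Termination.} For an internal index $v$, let $\rho_v$ and $\rho'_v$ count its occurrences as a row index and as a column index. Whenever the order does not increase, $\sum_v(\rho_v^2+\rho_v'^2)$ decreases. This is clear for the stationary term and when entries disappear. In the remaining case of Lemma \ref{lem:gain}(i), our choice of rule ensures $\rho_b\ge3$, and $(\rho_b-2)^2+2^2<\rho_b^2$. The number of entries is at most $2o$. So the procedure stops after a number of steps that depends only on $\fc$.

\textbf{Step 3: Negligible final terms.} If $o\ge8/\fc$, then $\fM\lesssim N(tm^2)^{o/2}\lesssim N^{-1}$. If $\ell\ge4$, then goodness gives $o\ge\max(5,2j+2)$. Therefore
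\[
\fM\lesssim t^jm^{o-4}\lesssim t\max(m,tm^2)\lesssim t\eta .
\]

\textbf{Step 4: The remaining terms.} Now $\ell\le3$ and no entry has an internal index. Among the $k+\ell$ row positions, $k$ are taken by the $x_l$, and the other $\ell$ are filled in pairs by free indices. Hence $\ell=2$ and $o=\nu+2$. Goodness gives $\nu\ge\max(2,2j)$. So the total weight $\bar w=\sum_{\mathbf c}w(\mathbf c)$ satisfies $|\bar w|\le CNt\tau$. In the dense case $\fM\lesssim Nt\tau\ep^2$ is negligible.

Outside the dense case, resonant pairs have opposite types. This excludes $k=1$. So $k=2$, the matrices $R_1,R_2$ have opposite types, and
\[
\fM=\sum_{i_1,i_2}\frac{\bar w(\zeta_1,\zeta_2)}N\sum_{e,e'}\Pi_{ee'}\,\E\big[f_{i_1i_2}(R_1^\circ)_{x_1e}(R_1^\circ)_{e'y_1}(R_2^\circ)_{x_2e}(R_2^\circ)_{e'y_2}\big].
\]
The points of $\cZ$ lie within $O(\ep^2)$ of $z_0$. By Cauchy's estimate, replacing $\zeta_1,\zeta_2$ by the centers of their discs changes $\bar w$ by $O(Nt\tau\cdot t\ep^2)$. This changes $\fM$ by $\lesssim t^2\tau$, which is negligible. Replacing each $R^\circ$ by $R$ is negligible by Lemma \ref{lem:bound}. What remains is $(\bar w/N)\,Q$.
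\end{proof}

\subsection{Derivatives of the counting function}

\begin{proposition}\label{prop:der}
Let $A$ be a deterministic matrix with entries $O(\tau)$ and absolute row sums $O(1)$.
\begin{enumerate}[leftmargin=*,label=(\roman*)]
\item If $D_{ab}$ is a Wirtinger derivative in $Z_{ab}$ of fixed order $J\ge3$, then $\tau^{(J-2)/2}\sum_{a,b}A_{ab}\E[D_{ab}\Phi]$ is reducible.
\item Let $D_{ab}$ be $\partial_{ab}\bar\partial_{ab}$ or, in the real case, $\partial_{ab}^2$ or $\bar\partial_{ab}^2$. Then $\sum_{a,b}A_{ab}\E[D_{ab}\Phi]$ is reducible in each of these cases:
\begin{enumerate}[label=(\alph*)]
\item the two types on which $D_{ab}$ acts form a non-resonant pair;
\item $A\one=0$ and $\Pi A=0$;
\item $S=\Pi$ and $A=\one\psi^T$, with $\sum_b\psi_b=0$ and $\sum_b\pi_b\psi_b=0$.
\end{enumerate}
\item In the dense case with $t=1$ and $m=\ep$, the sum in (c) is $\lesssim1$ even without the condition $\sum_b\pi_b\psi_b=0$.
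\end{enumerate}
\end{proposition}

\begin{proof}
(i) Apply \eqref{eq:der} and split the entries. The terms with $a\ne b$ have $j=0$, $\nu=J-2$ and $s+\ell=J$, so $o+\nu\ge5$. The terms with $a=b$ have $j=0$ and $\nu=J$. All of them are good, and Lemma \ref{lem:bound} and Proposition \ref{prop:good} apply.

(ii) The derivative $D_{ab}\Phi$ is a sum of terms
\[
f_{i_1i_2}\,(R_1)_{x_1a}(R_2)_{x_2a}\cdot(R_1)_{by_1}(R_2)_{by_2}
\qquad\text{and, in the real case,}\qquad
f_{i}\,R_{xa}\cdot R_{ba}R_{by}.
\]
Each has the form $F_aT_b$, where $T_b$ is a correlated pair with row index $b$ and $F_a$ does not depend on $b$. Put $\widetilde A=AU$. In all three cases $\widetilde A(\omega-S)=A$. The entries of $\widetilde A$ are $O(\tau)$, and its absolute row sums are $O(t)$. By \eqref{eq:double},
\begin{equation}\label{eq:first}
\sum_{a,b}A_{ab}\E[F_aT_b]=\omega\sum_{a,c}\widetilde A_{ac}\,\E[F_a(T_c-T^\circ_c)]+\sum_{a,c}\widetilde A_{ac}\,\cH_c(F_a).
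\end{equation}

Every term in the first sum on the right contains a delta. The delta $\delta_{ca}$ gives a good diagram function with $\nu=2$, up to negligible terms. Now consider a term with $\delta_{cy}$, where $y$ is external. By \eqref{eq:refine} it is $\lesssim tm$, with one exception. The exception is $\delta_{cy_1}\delta_{cy_2}$ when $i_1,i_2$ are paired in $f_{i_1i_2}$. That part of $f$ does not depend on the common value $y_1=y_2$, so the term contains the factor $\sum_c\widetilde A_{ac}$. This factor vanishes, because the pair is resonant and so $U\one=0$.

We count the second sum as in Lemma \ref{lem:gain}(ii), starting from order $2$. A term in which two summation indices coincide has $\nu\ge2$. A term with no coincidence and a cumulant of order at least three has $\nu\ge1$ and $o\ge4$. Slow terms have $o\ge4$. So all these terms are good. The terms that have a delta with an external index are negligible.

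What is left has $j=1$, $\nu=0$ and $o=4$. Its weight is a constant multiple of
\[
\widetilde A_{ac}S_{cd}S_{cd'}\,\mathbf 1\{a,c,d,d'\text{ distinct}\}.
\]
Each of $a$ and $c$ occurs exactly twice, as the column index of a correlated pair. If $t=1$ and $m=\ep$, these terms are $\lesssim N\ep^4=1$. This proves (iii).

To finish (ii), apply the transposed pair rule at $a$ in cases (a) and (b), and at $c$ in case (c). Apart from the stationary term, every resulting term is negligible, or has $\nu\ge2$ or $o\ge5$ and is good. In case (a) there is no stationary term. In case (b) the index $a$ no longer occurs in its entries, so we sum over $a$. Since $\Pi\widetilde A=0$,
\[
\sum_{a\notin\{c,d,d'\}}N\pi_a\widetilde A_{ac}=-\sum_{a\in\{c,d,d'\}}N\pi_a\widetilde A_{ac}=O(\tau).
\]
In case (c) the weight is $\omega^{-1}\psi_c\pi_d\pi_{d'}$, and in the same way $\sum_{c\notin\{a,d,d'\}}N\pi_c\psi_c=O(\tau)$. In both cases the stationary term is a diagram function with $j=0$ and $\nu=2$, which is good.
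\end{proof}

The choices made in these expansions depend only on types and index patterns. So each coefficient $\alpha$ is given by a fixed finite formula in $A$, $\pi$, the cumulants of the entries and the matrices $U$. It depends continuously on these data.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Enlarging the matrix}

Write $N_0$ for the original dimension. Add $N_0$ zero columns. Add also $N_0$ independent Gaussian rows of the same symmetry class, with variance $\pi_b$ in each original column $b$. This only adds zero eigenvalues. We keep the names $X,P$, put $N=2N_0$, extend $\pi$ by zero, and let $\Pi=\one\pi^T$. The number $n$ is unchanged.

The matrix $P$ is stochastic, $P\Pi=\Pi P=\Pi$, and \ref{A3} still holds. For $k\ge1$, $P^k-\Pi$ vanishes outside the original block. By \ref{A2}, the column sums of all powers $P^k$ are uniformly bounded. By \ref{B2} we have $|P^{t_N}-\Pi|\le\Pi/2$ entrywise. Hence $|P^k-\Pi|\le2^{-\lfloor k/t_N\rfloor}\Pi$ for $k\ge t_N$. Together with \ref{B1} and $\tau\ge t_N/N$, this shows that for $0\le\theta\le1$,
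\begin{equation}\label{eq:spread}
\sum_{k\ge1}e^{-k\theta/2+k/(4t_N)}\,|P^k-\Pi|\quad\text{is $t_\theta$-spread},\qquad t_\theta:=\min(t_N,1/\theta).
\end{equation}

\subsection{From \texorpdfstring{$P$}{P} to a rank-one profile}

Let $Y$ be an independent Gaussian matrix of the same symmetry class, with profile $\Pi$. For $0\le\theta\le1$ and $|\sigma|\le\tau\log^2N$ put
\[
Z=e^{-\sigma}\big(\sqrt{1-\theta}\,X+\sqrt\theta\,Y\big),\qquad \mathcal F(\theta,\sigma)=\E\Phi(Z).
\]
The profile of $Z$ is $S=e^{-2\sigma}(\Pi+(1-\theta)(P-\Pi))$. Thus $S^k(I-\Pi)=e^{-2\sigma k}(1-\theta)^k(P^k-\Pi)$. Since $t_N\sigma\to0$, \eqref{eq:spread} gives \ref{S1} and \ref{S2} with $t=t_\theta$. Condition \ref{S3} follows from \eqref{eq:cond} and $t_N\le N^{(1-\fc)/2}$.

Let $\mathcal L_{ab}=\partial_{ab}\bar\partial_{ab}$ in the complex case and $\mathcal L_{ab}=\frac12(\partial_{ab}+\bar\partial_{ab})^2$ in the real case. We differentiate and apply the cumulant expansion, which gives
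\[
\partial_\theta\mathcal F=e^{-2\sigma}\sum_{a,b}(\Pi-P)_{ab}\E[\mathcal L_{ab}\Phi]+\cdots,\qquad
\partial_\sigma\mathcal F=-2\sum_{a,b}S_{ab}\E[\mathcal L_{ab}\Phi]+\cdots .
\]
The dots stand for the terms with cumulants of order $J\ge3$. These cumulants are $e^{-J\sigma}(1-\theta)^{J/2}$ times those of $X_{ab}$. Their derivatives in $\theta$ and $\sigma$ are $O(P_{ab}\tau^{(J-2)/2})$, so Proposition \ref{prop:der}(i) covers these terms.

Part (ii)(b) covers the terms with $P-\Pi$. Outside the dense case, part (ii)(a) covers the terms $\Pi_{ab}\partial_{ab}^2$ and $\Pi_{ab}\bar\partial_{ab}^2$ of the real case. Taking real parts, we get
\begin{equation}\label{eq:partials}
\partial_\theta\mathcal F-\alpha Q\lesssim t_\theta\eta,\qquad
\partial_\sigma\mathcal F+(2e^{-2\sigma}-\beta)Q\lesssim t_\theta\eta .
\end{equation}
Here $\alpha,\beta$ are continuous real functions of $(\theta,\sigma)$ with $|\alpha|+|\beta|\le Ct_\theta\tau$. They do not depend on the rectangles or on $\cA$.

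In the dense case the first estimate holds with $\alpha=0$, and we put $\sigma(\theta)=0$. Otherwise we use Peano's theorem to choose a solution of
\begin{equation}\label{eq:ode}
\sigma'(\theta)=\frac{\alpha(\theta,\sigma)}{2e^{-2\sigma}-\beta(\theta,\sigma)},\qquad\sigma(1)=0 .
\end{equation}
Since $\int_0^1t_\theta\,d\theta=1+\log t_N$, it exists on $[0,1]$ and satisfies $|\sigma|\le C\tau\log N$. Along this solution the multiples of $Q$ in \eqref{eq:partials} cancel. With $r_N=e^{\sigma(0)}$ we obtain
\begin{equation}\label{eq:step1}
\E\Phi(X/r_N)-\E\Phi(Y)\lesssim\eta\log N .
\end{equation}

\subsection{From a rank-one profile to the Ginibre ensemble}

We now move $\pi$ to the uniform distribution $\pi'$ on the first $n$ of the added coordinates. Along the path, $Z$ is Gaussian and $S=\Pi$. Put $B=N^{7/8}$. We apply Sections \ref{sec:rules}--\ref{sec:diag} with $t=1$ and with $1/B$ in place of $\tau$. This is a dense case with $m=\ep$. Let $\Phi'$ be the function \eqref{eq:Phi} for this value of $m$. Since $\chi$ is non-increasing, $\Phi\ge\Phi'$.

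Let $n_*=\|\pi\|_2^{-2}$. For real $\mu\in[2B,n]$, let $p^\mu$ be the probability vector on the added coordinates $l=1,\dots,N_0$ that is proportional to $\min(1,(\mu-l)_+/B)$. Put $\kappa_\mu=\|p^\mu\|_2^{-2}$, so that $\mu-B-1\le\kappa_\mu\le\mu$. Define
\[
\pi^\mu=(1-a_\mu)\pi+a_\mu p^\mu,\qquad a_\mu=\frac{2\kappa_\mu}{n_*+\kappa_\mu}\in(0,1].
\]
The two supports are disjoint. Hence
\[
\|\pi^\mu\|_2^2=\frac{(n_*-\kappa_\mu)^2/n_*+4\kappa_\mu}{(n_*+\kappa_\mu)^2}=\frac1{n_*}.
\]

We have $\|p^\mu\|_\infty+\|\partial_\mu p^\mu\|_1=O(1/\mu)$ and $\|\partial_\mu p^\mu\|_\infty=O(1/(B\mu))$. It follows that $\partial_\mu\kappa_\mu=O(1)$ and $\partial_\mu a_\mu=O(1/N)$. Also $a_\mu=O(\mu/N)$, so $\|\pi^\mu\|_\infty=O(1/N)$. The velocity $\psi=N\partial_\mu\pi^\mu$ therefore satisfies
\[
\|\psi\|_1=O(1),\qquad\|\psi\|_\infty=O(1/B),\qquad\sum_b\psi_b=\sum_b\pi^\mu_b\psi_b=0 .
\]
In the time $\mu/N$, the derivative of $\E\Phi'$ is $\sum_{a,b}\psi_b\E[\mathcal L_{ab}\Phi']$. It is $\lesssim\eta$ by Proposition \ref{prop:der}(ii)(c).

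It remains to join $\pi$ to $\pi^{2B}$, and $\pi^n$ to $\pi'$. Both differences are $O(B/N)$ in $\ell^1$ and $O(1/N)$ in $\ell^\infty$. We traverse each of the two segments in time $B/N$. Then Proposition \ref{prop:der}(iii) applies, and the change in $\E\Phi'$ is $\lesssim B/N$. Thus, if $Y'$ is Gaussian with profile $\one\pi'^T$,
\begin{equation}\label{eq:step2}
\E\Phi'(Y)-\E\Phi'(Y')\lesssim\eta+N^{-1/8}.
\end{equation}

\subsection{Conclusion}

The nonzero eigenvalues of $Y'$ are those of its $n\times n$ principal block on the support of $\pi'$, which is a Ginibre matrix. By Proposition \ref{prop:gin}, both cutoffs in $\Phi'(Y')$ equal $1$ with probability $1-o(1)$. From \eqref{eq:step1}, \eqref{eq:step2} and $\Phi\ge\Phi'$ we get
\[
\PP\big(\mathbf n(X/r_N)\in\cA\big)\ge\E\Phi(X/r_N)\ge\PP\big(\mathbf n(Y')\in\cA\big)-o(1).
\]
The same inequality for the complement of $\cA$ gives the reverse bound. So the joint law of the counts in any finite family of our rectangles converges to the corresponding law for $\mathrm{Gin}_{z_0}$. This implies convergence of the point processes. \qed

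\section{Applications and further questions}\label{sec:appl}

\subsection{Applications}

In this section $\epsilon>0$ is fixed. The variables $\xi_{ab}$ are independent and centered, with $\E|\xi_{ab}|^2=1$, and their moments of each order are uniformly bounded. They are either all real or satisfy $\E\xi_{ab}^2=0$. We say that \emph{edge universality holds} if the conclusion of Theorem \ref{thm:main} holds at every $z_0$, except possibly at $\pm1$ in the real case.

\subsubsection{Random band matrices}

\begin{theorem}\label{thm:band}
On $(\mathbb Z/L\mathbb Z)^d$, with $N=L^d$ and $W<L/2$, let $X_{ab}=(2W+1)^{-d/2}\xi_{ab}$ if $|a-b|_\infty\le W$, and let $X_{ab}=0$ otherwise. Edge universality holds if
\[
W\ge L^{3/4+\epsilon}\quad(d=1),\qquad\qquad W\ge L^{2/(d+2)+\epsilon}\quad(d\ge2).
\]
For $d\le2$ it holds with $r_N=1$, and also at $z_0=\pm1$.
\end{theorem}

\begin{proof}
The profile is a tensor power of the one-dimensional profile. The eigenvalues of the latter are values of the normalized Dirichlet kernel. For $|l|\le L/2$, the $l$-th one has modulus at most $(1+c(Wl/L)^2)^{-1/2}$. This gives \ref{B2} with $t_N=O((L/W)^2)$, and it gives $(P^k)_{ab}\le C(N^{-1}+W^{-d}k^{-d/2})$. So we may take $\tau=CL/W^2$ for $d=1$, and $\tau=CW^{-d}\log L$ for $d\ge2$. Then \eqref{eq:cond} holds for some $\fc>0$, and $\tau\le N^{-1/2-\fc}$ if $d\le2$.
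\end{proof}

For $d\le2$, the exponents $3/4$ and $1/2$ are exactly those at which the mixing time reaches $N^{1/2}$.

\subsubsection{Dense and sparse matrices with a general profile}

\begin{theorem}\label{thm:sparse}
Let $C^{-1}\le Ns_{ab}\le C$, let $\lambda$ be the Perron eigenvalue of $(s_{ab})$, and let $N^\epsilon\le q\le N$. Let $\beta_{ab}$ be independent Bernoulli variables of mean $q/N$, independent of the $\xi_{ab}$. Then edge universality holds for $X_{ab}=(Ns_{ab}/\lambda q)^{1/2}\beta_{ab}\xi_{ab}$, with $\pi$ proportional to the product of the two Perron vectors. If $q\ge N^{1/2+\epsilon}$, it holds with $r_N=1$, and also at $z_0=\pm1$.
\end{theorem}

\begin{proof}
The entries of each Perron vector are comparable. So the normalized profile has entries of order $1/N$. Doeblin's argument gives $t_N=O(1)$. Conditions \ref{A3} and \ref{B1} hold with $\tau=C'/q$.
\end{proof}

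\subsubsection{Random signings of expanding digraphs}

\begin{theorem}\label{thm:sign}
Let $A$ be the adjacency matrix of a digraph on $N$ vertices in which all in-degrees and out-degrees equal $q\ge N^\epsilon$. Suppose that the second singular value of $A$ is at most $(1-\epsilon)q$. Then edge universality holds for $X_{ab}=q^{-1/2}A_{ab}\xi_{ab}$, with $n=N$ and $r_N=1+O(q^{-1}\log^2N)$.
\end{theorem}

\begin{proof}
We have $|(P^k)_{ab}-1/N|\le(1-\epsilon)^k$ and $(P^k)_{ab}\le1/q$. Take $t_N=O(\log N)$ and $\tau=t_N/q$.
\end{proof}

For random signs, this describes the new eigenvalues of a random $2$-lift of the digraph. No assumption on short cycles is needed.

\subsubsection{Sharpness of the mixing condition}

\begin{proposition}\label{prop:sharp}
Let $N$ be even and $0<\epsilon<1/4$. Let $P_0$ consist of two diagonal blocks with entries $2/N$. Let $X$ be complex Gaussian with profile $(1-\kappa)P_0+\kappa\one\one^T/N$, where $\kappa=N^{-1/2-\epsilon}$. This profile is $(t_N,\tau)$-mixing with $t_N\asymp N^{1/2+\epsilon}$ and $\tau\asymp t_N/N$. The process $\sum_j\delta_{\sqrt N(\lambda_j-1)}$ converges to the union of two independent copies of $\mathrm{Gin}_1$, each dilated by $\sqrt2$.
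\end{proposition}

\begin{proof}
The mixing parameters follow from $P^k-\Pi=(1-\kappa)^k(P_0-\Pi)$. Use the function $\mathbf 1\{\mathbf n\in\cA\}\chi(h)$, with $\delta$ small in terms of $\epsilon$, and let $\kappa$ increase from $0$. The derivative of the profile has entries $O(1/N)$. So in the derivative of the expectation every index is averaged and occurs in two factors. The argument of Lemma \ref{lem:bound} then uses only the bound on $h$, and it gives $\lesssim N\ep^2$. The total change is $\lesssim N^{-\epsilon}$. At $\kappa=0$ we have two independent Ginibre matrices of size $N/2$, and Proposition \ref{prop:gin} applies to each. We conclude as in Section \ref{sec:proof}.
\end{proof}

The limit has intensity $(2\pi)^{-1}\operatorname{erfc}(\operatorname{Re}\zeta)$, so it is not a translate of $\mathrm{Gin}_1$.

\subsection{Further questions}

\begin{enumerate}[leftmargin=*,label=(\roman*)]
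\item \textbf{Band matrices in dimension $d\ge3$.} The condition $t_N\ll N^{1/2}$ alone suggests the threshold $L^{1-d/4}$, which is below the range of Theorem \ref{thm:band}. Reaching it would require using the spatial decay of the short entries. We have also not proved that universality fails for band matrices below the Thouless threshold.
\item \textbf{Real edge points.} For real matrices at $z_0=\pm1$, the case $k=1$ also survives in Step 4 of Proposition \ref{prop:good}. To remove the extra assumption on $\tau$, one has to show that its coefficient matches that of the case $k=2$.
\item \textbf{Bounded degree.} Our expansion needs $\tau\le N^{-\fc}$. Does Theorem \ref{thm:sign} remain true for expanding digraphs of fixed degree with few short cycles?
\end{enumerate}

\appendix
\section{The resolvent of a Ginibre matrix at the edge}\label{app}

Let $M$ be a real or complex $n\times n$ Ginibre matrix with entries of variance $1/n$, and let $G=(z-M)^{-1}$.

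\begin{lemma}\label{lem:small}
For fixed $A>0$, uniformly in $\big||z|-1\big|\le An^{-1/2}$, we have $\E(n^{-3/4}\|G\|_\HS)^{1/2}\le C$.
\end{lemma}

\begin{proof}
Householder conjugations that fix $e_1$ bring $M$ to Hessenberg form with independent entries; see for example \cite{TV15}. The entries on and above the diagonal keep their law. The subdiagonal is $b_{n-1},\dots,b_1$, where $b_k$ is the norm of a vector of $k$ independent entries of $M$. We condition on the $b_k$.

Let $M_k$ be the lower right $k\times k$ block, and let $\rho_k$ be its first row. Starting from $u_1=1$ and $w_1=z-\rho_1$, define
\[
u_{k+1}=\frac{(w_k,\,b_ku_k)}{\sqrt{|w_k|^2+b_k^2}},\qquad w_{k+1}=\frac{zw_k}{\sqrt{|w_k|^2+b_k^2}}-\rho_{k+1}u_{k+1}.
\]
By induction, $\|u_k\|=1$ and $(z-M_k)u_k=w_ke_1$. So $\|Ge_1\|=1/|w_n|$. Given the past, $\rho_{k+1}u_{k+1}$ is a centered Gaussian vector in $\mathbb R^2$ whose covariance has trace $1/n$.

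Put $K_v(w)=v^{-1/2}e^{-|w|^2/2v}$. If $\xi$ is such a Gaussian vector, with covariance eigenvalues $s_1,s_2$, then $\E K_v(w+\xi)\le K_{v+1/n}(w)$. This follows by direct integration, since $(v+s_1)(v+s_2)\ge v(v+1/n)$. Next, $e^{-as/(1+s)}\le e^{-as}+C/a$ for $a,s>0$. With $\lambda_k=|z|/b_k$, the two bounds give
\[
\E[K_{v_{k+1}}(w_{k+1})\mid\text{past}]\le\lambda_k^{-1}K_{v_k}(w_k)+C(v_{k+1}+1/n)^{1/2},\qquad v_k:=\frac{v_{k+1}+1/n}{\lambda_k^2}.
\]

Start from $v_n=y^2n^{-1/2}$ with $0<y\le1$, and iterate down to $k_0=n-\lfloor\sqrt n\rfloor$. Let $\Xi\ge1$ be the maximum of $(\prod_{k\in I}\lambda_k)^{\pm1}$ over intervals $I\subset[k_0,n-1]$. Then $v_k\le2\Xi^2n^{-1/2}$ for all these $k$, and $v_{k_0}\ge\Xi^{-2}n^{-1/2}/2$. Therefore $\E[K_{v_n}(w_n)\mid b]\le C\Xi^2n^{1/4}$.

The $\lambda_k$ are independent, and $\E\lambda_k^a=1+O(n^{-1/2})$ for each fixed real $a$. Doob's inequality for the normalized products gives $\E\Xi^2\le C$. Hence $\PP(|w_n|\le yn^{-1/4})\le Cy$, and so $\E\|Ge_1\|^{1/2}\le Cn^{1/8}$.

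By invariance we may replace $e_1$ by an independent uniform unit vector $u$. Given $G$, we have $\E_u\|Gu\|^2=\|G\|_\HS^2/n$ and $\E_u\|Gu\|^4\le3\|G\|_\HS^4/n^2$. H\"older's inequality yields $\E_u\|Gu\|^{1/2}\ge c(\|G\|_\HS/\sqrt n)^{1/2}$, which completes the proof.
\end{proof}

\begin{proposition}\label{prop:gin}
With probability $1-o(1)$, $\ \sup_{z\in\Gamma}\|G(z)\|_\HS\le n^{3/4}\log n$. For the matrix $Y'$ of Section \ref{sec:proof} and $m=\ep$, we have $h\le1$ and $H\le1$ with probability $1-o(1)$.
\end{proposition}

\begin{proof}
Almost surely, $\mathrm{Gin}_{z_0}$ has no point on the boundaries of the rectangles. So the probability that $M$ has an eigenvalue within $rn^{-1/2}$ of $\Gamma$ tends to zero as $n\to\infty$ and then $r\to0$. If there is no such eigenvalue, the subharmonicity of $\|G\|_\HS^{1/2}$ gives
\[
\sup_\Gamma\,(n^{-3/4}\|G\|_\HS)^{1/2}\le\frac n{\pi r^2}\int_{|z-z_0|\le An^{-1/2}}(n^{-3/4}\|G(z)\|_\HS)^{1/2}\,d^2z
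\]
for a suitable fixed $A$. By Lemma \ref{lem:small}, the right side has expectation $O(r^{-2})$. This proves the first claim.

Fix $z\in\cZ$. Conjugate $M$ by an independent Haar orthogonal or unitary matrix, which preserves its law. Concentration on the sphere then gives, with overwhelming probability and for $x\ne y$,
\[
\|Ge_y\|\le n^{-1/2}\log n\,\|G\|_\HS,\qquad |G_{xy}|\le n^{-1/2}\log n\,\|Ge_y\| .
\]
On the diagonal, $zG^\circ_{yy}=\sum_dM_{yd}G_{dy}$. The line spanned by $Ge_y$ is determined by the rows of $M$ other than row $y$. So the second bound also holds for $zG^\circ_{yy}$.

For $Y'$, the columns of $G^\circ$ outside the Ginibre block vanish. An entry in one of the other rows is $z^{-1}$ times the product of an independent Gaussian row with $Ge_y$, so it obeys the same bound. Thus, with probability $1-o(1)$, all entries of $G^\circ$ are at most $\ep\log^4N$ for all $z\in\cZ$. Then $h\le1$ and $H\le1$.
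\end{proof}

\begin{thebibliography}{CHNR18}
\small
\bibitem[AEK21]{AEK21} J.~Alt, L.~Erd\H os and T.~Kr\"uger. Spectral radius of random matrices with independent entries. \emph{Probab. Math. Phys.} 2 (2021).
\bibitem[BS09]{BS09} A.~Borodin and C.~D.~Sinclair. The Ginibre ensemble of real random matrices and its scaling limits. \emph{Comm. Math. Phys.} 291 (2009).
\bibitem[CCEJ25]{CCEJ25} A.~Campbell, G.~Cipolloni, L.~Erd\H os and H.~C.~Ji. On the spectral edge of non-Hermitian random matrices. \emph{Ann. Probab.} (2025).
\bibitem[CES21]{CES21} G.~Cipolloni, L.~Erd\H os and D.~Schr\"oder. Edge universality for non-Hermitian random matrices. \emph{Probab. Theory Related Fields} 179 (2021).
\bibitem[CEX23]{CEX23} G.~Cipolloni, L.~Erd\H os and Y.~Xu. Universality of extremal eigenvalues of large random matrices. arXiv:2312.08325.
\bibitem[CHNR18]{CHNR18} N.~Cook, W.~Hachem, J.~Najim and D.~Renfrew. Non-Hermitian random matrices with a variance profile (I). \emph{Electron. J. Probab.} 23 (2018).
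\bibitem[EKYY13]{EKYY13} L.~Erd\H os, A.~Knowles, H.-T.~Yau and J.~Yin. Delocalization and diffusion profile for random band matrices. \emph{Comm. Math. Phys.} 323 (2013).
\bibitem[FH99]{FH99} P.~J.~Forrester and G.~Honner. Exact statistical properties of the zeros of complex random polynomials. \emph{J. Phys. A} 32 (1999).
\bibitem[FM09]{FM09} P.~J.~Forrester and A.~Mays. A method to calculate correlation functions for $\beta=1$ random matrices of odd size. \emph{J. Stat. Phys.} 134 (2009).
\bibitem[Han26]{Han26} Y.~Han. Poisson and Ginibre statistics for non-Hermitian Gaussian block band matrices. arXiv:2612.04018.
\bibitem[He23]{He23} Y.~He. Edge universality of sparse Erd\H os--R\'enyi digraphs. arXiv:2304.04723.
\bibitem[HK17]{HK17} Y.~He and A.~Knowles. Mesoscopic eigenvalue statistics of Wigner matrices. \emph{Ann. Appl. Probab.} 27 (2017).
\bibitem[HL25]{HL25} W.~Hachem and M.~Louvaris. On the spectral radius and the characteristic polynomial of a random matrix with independent elements and a variance profile. arXiv:2501.03657.
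\bibitem[KKP96]{KKP96} A.~Khorunzhy, B.~Khoruzhenko and L.~Pastur. Asymptotic properties of large random matrices with independent entries. \emph{J. Math. Phys.} 37 (1996).
\bibitem[LS18]{LS18} J.~O.~Lee and K.~Schnelli. Local law and Tracy--Widom limit for sparse random matrices. \emph{Probab. Theory Related Fields} 171 (2018).
\bibitem[LZ25]{LZ25} D.-Z.~Liu and G.~Zou. Edge universality for inhomogeneous random matrices. arXiv:2508.17838.
\bibitem[LZ26]{LZ26} D.-Z.~Liu and G.~Zou. Edge universality for inhomogeneous random matrices II: Markov chain comparison and critical statistics. arXiv:2604.20215.
\bibitem[MO24]{MO24} A.~Maltsev and M.~Osman. Bulk universality for complex non-Hermitian matrices with independent and identically distributed entries. \emph{Probab. Theory Related Fields} (2024).
\bibitem[Sod10]{Sod10} S.~Sodin. The spectral edge of some random band matrices. \emph{Ann. of Math.} 172 (2010).
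\bibitem[SS25]{SS25} M.~Shcherbina and T.~Shcherbina. Characteristic polynomials of non-Hermitian random band matrices. arXiv:2510.04255.
\bibitem[TV15]{TV15} T.~Tao and V.~Vu. Random matrices: universality of local spectral statistics of non-Hermitian matrices. \emph{Ann. Probab.} 43 (2015).
\bibitem[YYY21]{YYY21} F.~Yang, H.-T.~Yau and J.~Yin. Delocalization and quantum diffusion of random band matrices in high dimensions I: Self-energy renormalization. arXiv:2104.12048.
\end{thebibliography}

\end{document}
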